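\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper, centering]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\HH{\mathcal{H}}
\def\Sol{\mathcal{S}}
\def\DD{\mathcal{D}}
\def\Adm{\mathcal{A}}
\def\pscal#1#2{\langle#1,\,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Defect energies minimized by the distance function]
{The sharp range of defect energies minimized by the distance function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Eikonal equation, distance function, defect energy, uniqueness}
\subjclass[2020]{Primary 49J10; Secondary 35F21, 49Q20}

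\begin{abstract}
We study the integral of the $p$-th power of the jump of the gradient, among the solutions of the eikonal equation that have $BV$ gradient and vanish on the boundary of a bounded set $\Omega\subset\R^n$.
For $p=1$ we prove that the distance from the boundary is the only minimizer, up to sign, in every convex or smooth mean convex domain of any dimension.
For non-negative solutions we determine all exponents for which the distance is a minimizer in every convex domain: they are $1\leq p\leq 3$ if $n=2$, and $p=1$ if $n\geq 3$.
We also extend to all dimensions a theorem of Aviles and Giga on the total variation of the Hessian.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the minimization problem
\begin{equation}\label{f:E}
\min_{u\in\Sol(\Omega)} E_p(u),\qquad
E_p(u)=\int_{J_u} s_u^p\, d\HH^{n-1},\qquad s_u:=\tfrac12|Du^+-Du^-| .
\end{equation}
Here $\Omega\subset\R^n$, $n\geq 2$, is a bounded connected open set, $p>0$, and $\Sol(\Omega)$ consists of the Lipschitz functions on $\overline\Omega$ such that
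\[
|Du|=1\ \text{a.e.\ in }\Omega,\qquad Du\in BV(\Omega;\R^n),\qquad u=0\ \text{on }\partial\Omega .
\]
The set $J_u\subset\Omega$ is the jump set of $Du$, and $Du^\pm$ are the traces on its two sides. For convex $\Omega$ we also consider the subclass $\Sol_+(\Omega)$ where the boundary trace of $Du$ is the inward normal. It contains every non-negative element of $\Sol(\Omega)$.

The natural candidate in \eqref{f:E} is the distance $d$ from $\partial\Omega$, which is the largest element of the class. We ask for which $n$ and $p$ it is a minimizer in all convex domains, and whether it is the only one.

Energies of this kind were proposed by Aviles and Giga \cite{AG87} to describe the defects of smectic liquid crystals. The cubic one arises in the theory of thin film blisters, where Ortiz and Gioia \cite{OG} conjectured that the distance function is selected; see \cite{LM,Ma} for the status of this conjecture. The power laws were studied in \cite{ADM}, and the minimality of $d$ in convex domains is discussed as an open question in \cite{IM,BM}.

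The closest earlier result is in \cite{AG96}. There it is proved that in a \textsl{planar} convex domain $d$ is the unique minimizer of the total variation $|D^2u|(\Omega)$ among non-negative solutions. This covers $p=1$ in convex polygons. It does not cover curved boundaries, because $E_1$ ignores the diffuse part of $D^2u$. For $p=3$ the answer is known in discs \cite{JOP}, and in ellipses and stadiums \cite{JK,IM,Ma}. On the negative side, $d$ need not be a minimizer in non-convex domains \cite{AG96,IM}, nor in convex ones when $p<1$ \cite{BM}. We are not aware of a positive result valid in all convex domains for any value of $p$.

Our aim is to determine the exact range of exponents. We prove the following.
\begin{itemize}
\item[(a)] If $p=1$, then $d$ and $-d$ are the only minimizers in $\Sol(\Omega)$, for every $n$ and every convex, or $C^2$ mean convex, domain (Theorem~\ref{t:lin}).
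\item[(b)] If $n=2$ and $1<p\leq 3$, then $d$ is the only minimizer in $\Sol_+(\Omega)$, for every convex domain (Theorem~\ref{t:plane}).
\item[(c)] For every other pair $(n,p)$ there is a convex domain in which some non-negative solution has less energy than $d$ (Corollary~\ref{c:sharp}).
\end{itemize}
We do not decide whether the minimality in (b) extends to all of $\Sol(\Omega)$; see Remark~\ref{r:sign}.

The guiding idea comes from the work of Crasta and Malusa \cite{CM} on the functionals $\int_\Omega[h(Du)-fu]\,dx$. They test the non-negative function $d-u$ against a transport equation, and find that a minimizer agrees with $d$ on the support of $f$. A max-convolution with cones then shows that $u=d$ everywhere, provided that this support contains the singular set $\Sigma$ of $d$.

Problem \eqref{f:E} has no source term, but a convex domain supplies one, namely the non-negative measure $\mu=-\Delta d$. Its support always contains $\Sigma$. By testing functions of $d\mp u$ against the fields $Dd\pm Du$ we obtain
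\begin{equation}\label{f:intro}
E_1(u)-E_1(d)\geq \tfrac12\,\mu\big(\{|u|<d\}\big),
\end{equation}
and (a) follows from the criterion of \cite{CM}.

For $p>1$ small jumps are cheap, and this argument is not enough. We then replace the cones by paraboloids. Convolutions with paraboloids give a monotone quantity that joins $E_3(u)$ to an expression controlled by the inequality $u\leq d$. Equality again forces $u=d$ on $\Sigma$. The comparison so obtained holds for a class of concave data that is invariant under Lorentz transformations of the graphs. Averaging over these transformations turns the cost $s^3$ into $s^3/(1+\lambda s^2)$, for any $\lambda\geq 0$. Superpositions of these costs give every $s^p$ with $1<p<3$.

\smallskip
Section~\ref{s:prel} collects the notation and the uniqueness criterion. Statement (a) is proved in Section~\ref{s:lin}, and (b) in Section~\ref{s:plane}. In Section~\ref{s:ext} we remove the restrictions on the dimension and on the sign from the theorem of \cite{AG96}, and we build the examples needed for (c).

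\section{Notation and preliminaries}\label{s:prel}

\subsection{Basic notation}
We write $\pscal{x}{y}$ for the scalar product, $B_r(x)$ for open balls, and $\HH^k$ for Hausdorff measures. An integral with no indicated domain is taken over the whole space with respect to Lebesgue measure. Elements of $\Sol(\Omega)$, as well as $d$, are extended by zero unless otherwise stated. They are then $1$-Lipschitz on $\R^n$, and $|u|\leq d$ for every $u\in\Sol(\Omega)$.

\subsection{Gradients of bounded variation}\label{ss:bv}
Let $u$ be Lipschitz with $Du\in BV_{loc}$. We use the following facts from \cite[Chapter~3]{AFP}. The set $J_u$ is countably $\HH^{n-1}$-rectifiable, and $\HH^{n-1}$-a.e.\ point outside $J_u$ is a Lebesgue point of $Du$. At such a point $u$ is differentiable. The measure $D^2u$ is the sum of a jump part $D^2_ju$, carried by $J_u$, and a diffuse part $\widetilde D^2u$. Their traces are denoted by $\Delta_ju$ and $\widetilde\Delta u$. By \cite[Prop.~3.92]{AFP},
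\begin{equation}\label{f:loc}
\begin{gathered}
|\widetilde D^2u|\ \text{vanishes on sets that are $\sigma$-finite for $\HH^{n-1}$,}\\
\text{and on the set of Lebesgue points of $Du$ where $Du=0$.}
\end{gathered}
\end{equation}

Suppose in addition that $|Du|=1$ a.e. Let $x\in J_u$, let $\nu$ be the normal at $x$, and put $s=s_u(x)\in(0,1]$. As $r\to0$, locally uniformly in $y$,
\begin{equation}\label{f:blow}
\frac{u(x+ry)-u(x)}{r}\longrightarrow\pscal{a}{y}\mp s\,|\pscal{\nu}{y}|,
\qquad a\perp\nu,\quad |a|^2+s^2=1 .
\end{equation}
We call $x$ a \textsl{ridge} point ($x\in J_u^+$) if the upper sign holds, and a \textsl{valley} point ($x\in J_u^-$) otherwise. On $J_u^\pm$ we have $D^2_ju=\mp2s_u\,\nu\otimes\nu\,\HH^{n-1}$. In particular
\begin{equation}\label{f:jump}
|\Delta_ju|(A)=2\int_{J_u\cap A}s_u\,d\HH^{n-1}\qquad\text{for every Borel set }A .
\end{equation}

If $\Omega$ is convex and $u\in\Sol(\Omega)$, the same blow-up at the boundary shows that the trace of $Du$ is a unit normal $\HH^{n-1}$-a.e.\ on $\partial\Omega$. It is the inward one when $u\geq0$.

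\subsection{The distance function}
The next lemma is the uniqueness criterion of \cite[Section~4]{CM}. We include a proof, since we need it without any smoothness of the domain.

\begin{Lemma}\label{l:cone}
Let $g$ be $1$-Lipschitz and bounded above on $\R^n$, and let $A=\{g>c\}$, where $c\geq-\infty$. Let $\Sigma$ be the set of points of $A$ at which $g$ is not differentiable, and assume that $|Dg|=1$ on $A\setminus\Sigma$.
\begin{itemize}
\item[(i)] If $\overline B_r(x)\subset A\setminus\Sigma$, then $g(x+rDg(x))=g(x)+r$.
\item[(ii)] If $w$ is $1$-Lipschitz, $w\leq g$ in $A$ and $w=g$ on $\Sigma$, then $w=g$ in $A$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) For $0<\theta<1$, the maximum of $g(y)-\theta|y-x|$ on $\overline B_r(x)$ is not attained in the interior, because $|Dg|=1$. Letting $\theta\to1$ we find $y\in\partial B_r(x)$ with $g(y)=g(x)+r$. Then $g$ has slope one on the segment from $x$ to $y$, so that $y=x+rDg(x)$.

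(ii) By continuity, $w=g$ on $\overline\Sigma$. Take $x\in A\setminus\overline\Sigma$. Let $z$ be the last point of the half-line $x+tDg(x)$, $t\geq0$, at which $g(z)=g(x)+|z-x|$. Then $z\in A$. If $z\notin\overline\Sigma$, then $Dg(z)=Dg(x)$, and (i) allows us to go beyond $z$. Hence $z\in\overline\Sigma$, and
$w(x)\geq w(z)-|z-x|=g(x)$.
\end{proof}

The lemma applies to $g=d$ and $A=\Omega$.

\section{The linear energy}\label{s:lin}

In this section the domain is assumed to satisfy
\begin{equation}\label{f:H}
Dd\in BV(\Omega;\R^n),\qquad \mu:=-\Delta d\geq0\ \text{ in }\Omega .
\end{equation}
If $\Omega$ is convex, then $d$ is the restriction of a concave function on $\R^n$, and \eqref{f:H} holds. If $\Omega$ is of class $C^2$, then $d$ is $C^2$ near $\partial\Omega$ and locally semiconcave inside, so $Dd\in BV$. In this case $\mu\geq0$ if and only if $\partial\Omega$ has non-negative mean curvature \cite{LLL}.

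We write $\mu=\mu_j+\widetilde\mu$ for the splitting into jump and diffuse parts. Both are non-negative, and $\mu_j(\Omega)=2E_1(d)$. Given $u\in\Sol(\Omega)$, we consider the disjoint contact sets and their union,
\[
C^\pm:=\{x\in\Omega;\ u(x)=\pm d(x)\},\qquad C:=C^+\cup C^- .
\]

\begin{Proposition}\label{p:contact}
Assume \eqref{f:H} and let $u\in\Sol(\Omega)$. Then $\widetilde D^2u=\pm\widetilde D^2d$ as measures on $C^\pm$, and
\begin{equation}\label{f:contact}
2\int_{J_u\cap C}s_u\,d\HH^{n-1}\geq\mu_j(C)+2\mu(\Omega\setminus C).
\end{equation}
\end{Proposition}

\begin{proof}
The function $d\mp u$ attains its minimum at every point of $C^\pm$. Its gradient therefore vanishes at each of its Lebesgue points lying in $C^\pm$. The first assertion follows from \eqref{f:loc}.

For $k\geq1$ put $\zeta_k:=\min\{(k(d-u)-1)^+,1\}$. This function is Lipschitz, has compact support in $\Omega$, and increases to the indicator of $\Omega\setminus C^+$. Almost everywhere $D\zeta_k$ is a multiple of $Dd-Du$, and
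\[
\pscal{Dd-Du}{Dd+Du}=|Dd|^2-|Du|^2=0 .
\]
Hence $\zeta_k$ has zero integral with respect to the finite measure $\Delta d+\Delta u$. We let $k\to\infty$, and then repeat the argument for $-u$. This gives
\[
\Delta u(\Omega\setminus C^+)=\mu(\Omega\setminus C^+),\qquad
\Delta u(\Omega\setminus C^-)=-\mu(\Omega\setminus C^-).
\]
Subtracting, we get
\[
\Delta u(C^-)-\Delta u(C^+)=\mu(C)+2\mu(\Omega\setminus C).
\]
By the first assertion, the diffuse part of $\Delta u$ contributes exactly $\widetilde\mu(C)$ to the left-hand side. Thus
\[
\Delta_ju(C^-)-\Delta_ju(C^+)=\mu_j(C)+2\mu(\Omega\setminus C),
\]
and \eqref{f:contact} follows from \eqref{f:jump}.
\end{proof}

\begin{Theorem}\label{t:lin}
Let $\Omega\subset\R^n$ be a bounded connected open set satisfying \eqref{f:H}. Then \eqref{f:intro} holds for every $u\in\Sol(\Omega)$, and the minimizers of $E_1$ in $\Sol(\Omega)$ are exactly $d$ and $-d$.
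\end{Theorem}

\begin{proof}
Since $\mu\geq\mu_j$, the right-hand side of \eqref{f:contact} is at least $\mu_j(\Omega)+\mu(\Omega\setminus C)$. This proves \eqref{f:intro}.

If $u$ is a minimizer, then $\mu(\Omega\setminus C)=0$. So $d$ is harmonic, hence smooth, in the open set $\Omega\setminus C$. Therefore $|u|=d$ on $\Sigma$, and Lemma~\ref{l:cone}(ii) gives $|u|=d$ in $\Omega$. As $\Omega$ is connected and $d>0$ there, $u=\pm d$.
\end{proof}

\begin{Remark}
The proof only counts the jumps of $Du$ that lie on the contact set. By \eqref{f:contact}, these pay twice for the part of $\mu$ that $u$ avoids.
\end{Remark}

\section{Superlinear energies in the plane}\label{s:plane}

From here to the end of the section $n=2$. For a cost $f\colon(0,1]\to[0,\infty)$ we put $E_f(u):=\int_{J_u}f(s_u)\,d\HH^1$. Our goal is the following result.

\begin{Theorem}\label{t:plane}
Let $\Omega\subset\R^2$ be a bounded convex open set, and let
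\begin{equation}\label{f:cost}
f(s)=\int_{[0,\infty)}\frac{s^3}{1+\lambda s^2}\,dm(\lambda),
\end{equation}
where $m\neq0$ is a non-negative measure with $\int(1+\lambda)^{-1}dm<\infty$. Then $d$ is the unique minimizer of $E_f$ in $\Sol_+(\Omega)$. In particular this holds for $E_p$ whenever $1<p\leq3$.
\end{Theorem}

We need a class of data that is stable under Lorentz transformations.

\begin{Definition}\label{d:class}
A function $g\colon\R^2\to\R$ belongs to $\DD$ if it is differentiable outside a compact set and
\begin{equation}\label{f:g}
g(x)=\min_{|e|=1}\,[h(e)-\pscal{x}{e}]
\end{equation}
for some continuous $h$. For $g\in\DD$, the class $\Adm(g)$ consists of the Lipschitz functions $u$ on $\R^2$ such that $|Du|=1$ a.e., $Du\in BV_{loc}$, and $u=g$ outside a compact set. Energies of these functions are computed on the whole plane.
\end{Definition}

Every $g\in\DD$ is concave and $1$-Lipschitz, and $g(x)+|x|$ is bounded. If $e$ attains the minimum in \eqref{f:g}, then
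\begin{equation}\label{f:ray}
g(x+te)=g(x)-t\qquad\forall t\geq0 .
\end{equation}
Hence $Dg(x)=-e$ at points of differentiability, and Lemma~\ref{l:cone} applies with $A=\R^2$. Moreover $g\in\Adm(g)$. Taking $t$ large in \eqref{f:ray}, we see that $u\leq g$ for every $u\in\Adm(g)$.

For a $1$-Lipschitz function $w$ and $t>0$ define
\[
P_tw(y):=\max_x\Big[w(x)-\frac{|x-y|^2}{2t}\Big]-\frac t2,\qquad Q_tw:=-P_t(-w),
\]
and let $P_0$ and $Q_0$ be the identity. We set $W(\xi):=1-|\xi|^2$. The following properties of these Hopf--Lax operators are standard (see e.g.\ \cite{CS}). The maximum is attained in $\overline B_t(y)$. Both families are order-preserving semigroups on $1$-Lipschitz functions, they are $\frac12$-Lipschitz in $t$, and $P_tw\leq w\leq Q_tw$. For a.e.\ $(t,y)$,
\begin{equation}\label{f:HL}
\partial_tP_tw=-\tfrac12W(DP_tw),\qquad \partial_tQ_tw=\tfrac12W(DQ_tw).
\end{equation}
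Writing the variable of minimization as $x-t\xi$, we get
\begin{equation}\label{f:QP}
Q_tP_tw(x)=\min_{|\xi|\leq1}\max_{z}\Big[w(z)-\pscal{\xi}{z-x}-\frac{|z-x|^2}{2t}\Big].
\end{equation}
Thus $Q_tP_tw\geq w$. If $w$ is concave, equality holds and $P_tw$ is concave too.

Let $u\in\Adm(g)$, and let $Z$ be a compact set outside which $u=g$ and $g$ is differentiable. By Lemma~\ref{l:cone}(i) and \eqref{f:ray}, $P_Ru=Q_Ru=g$ at distance greater than $R$ from $Z$. Consequently $Q_tP_Ru=g$ at distance greater than $2R$, for $0\leq t\leq R$. All the integrals below therefore have compactly supported integrands.

We first show that the operators detect the cubic energy at small scales.

\begin{Proposition}\label{p:small}
Let $g\in\DD$ and $u\in\Adm(g)$. Then
\[
\lim_{R\to0}\frac3{R^2}\int(u-P_Ru)=\int_{J_u^+}s_u^3\,d\HH^1,\qquad
\lim_{R\to0}\frac3{R^2}\int(Q_Ru-u)=\int_{J_u^-}s_u^3\,d\HH^1 .
\]
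\end{Proposition}

\begin{proof}
We prove the first formula. The second follows by the same argument applied to $-u$. Put $\delta_R:=u-P_Ru$, so that $0\leq\delta_R\leq R/2$. Let $R\leq1$, and let $\beta$ be the restriction of $|D^2u|$ to a disc containing the $4$-neighborhood of $Z$.

Given $\varepsilon>0$, rectifiability provides a set $K\subset J_u$ with $\beta(J_u\setminus K)<\varepsilon$ of the following kind. It is a finite disjoint union of compact sets $K_i$. In suitable orthonormal coordinates, $K_i$ is the graph over a compact set $I_i\subset\R$ of a function $\psi_i\in C^1(\R)$ with $|\psi_i'|\leq1$. At every point of $K_i$, the normal $\nu$ in \eqref{f:blow} is normal to this graph. The sets
\[
N_i:=\{(r,\psi_i(r)+R\sigma);\ \dist(r,I_i)\leq2R,\ |\sigma|\leq4\}
\]
are disjoint for small $R$, and they cover the closed $2R$-neighborhood of $K$.

Let $r\in I_i$ and $x=(r,\psi_i(r))$. A direct computation on the limit function in \eqref{f:blow} gives
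\[
\lim_{R\to0}\frac{\delta_R(r,\psi_i(r)+R\sigma)}{R}=
\begin{cases}
\frac12\big[(s_u(x)-|\nu_2\sigma|)^+\big]^2&\text{if }x\in J_u^+,\\
0&\text{if }x\in J_u^- .
\end{cases}
\]
Since $|\nu_2|\geq1/\sqrt2$, the first expression has integral $s_u^3/(3|\nu_2|)$ over $|\sigma|\leq4$. The measure of $\{r;\ 0<\dist(r,I_i)\leq2R\}$ tends to zero, and $d\HH^1=dr/|\nu_2|$ on $K_i$. By dominated convergence,
\begin{equation}\label{f:inner}
\lim_{R\to0}\frac3{R^2}\int_{\bigcup_iN_i}\delta_R=\int_{K\cap J_u^+}s_u^3\,d\HH^1 .
\end{equation}

It remains to estimate the integral over $Y:=\{\delta_R>0\}\setminus\bigcup_iN_i$. For every unit vector $e$ and a.e.\ $y$,
\[
\delta_R(y)\leq u(y)-u(y+Re)+R=\frac12\int_0^R|Du(y+re)-e|^2\,dr .
\]
Fix $z\in Y$. Let $\bar\xi$ be the mean of $Du$ on $B:=B_{2R}(z)$, and let $e$ be a unit vector closest to $\bar\xi$. Then $|Du-e|\leq2|Du-\bar\xi|\leq4$ a.e. The Sobolev--Poincar\'e inequality and the Poincar\'e inequality in $BV$ yield
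\[
\int_{B_R(z)}\delta_R\leq2R\int_B|Du-\bar\xi|^2\leq c_0R\,\min\{\beta(B)^2,\,R\beta(B)\},
\]
with an absolute constant $c_0$. Let $z$ range over a maximal $R$-separated subset of $Y$. The balls $B_R(z)$ cover $Y$, while the balls $B_{2R}(z)$ have bounded overlap and do not meet $K$. Hence
\[
\frac1{R^2}\int_Y\delta_R\leq c_1\int_{\R^2\setminus K}\min\Big\{\frac{\beta(B_{4R}(x))}{R},\,1\Big\}\,d\beta(x).
\]
The integrand tends to zero outside the set $T$ where $\beta$ has positive upper $1$-density. This set is $\sigma$-finite for $\HH^1$, so $\beta(T\setminus J_u)=0$ by \eqref{f:loc}. The upper limit of the right-hand side is thus at most $c_1\varepsilon$. We also have $\int_{J_u\setminus K}s_u^3\,d\HH^1\leq\varepsilon$. Since $\varepsilon$ is arbitrary, the claim follows from \eqref{f:inner}.
\end{proof}

The link between small and large scales is provided by the quantity
\begin{equation}\label{f:F}
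F_u(R):=\frac3{R^2}\int(Q_RP_Ru-P_Ru)-\frac{\pi R}4,\qquad R>0 .
\end{equation}
The functions $Q_tP_Ru$ used in the next proof are the regularizations of Lasry and Lions \cite{LL}, and the polynomial expansion is a version of Steiner's formula.

\begin{Proposition}[Monotonicity]\label{p:mono}
Let $g\in\DD$ and $u\in\Adm(g)$. Then $F_u$ is non-increasing, and for every $R>0$
\[
F_u(R)\leq E_3(u),\qquad F_g(R)=E_3(g).
\]
\end{Proposition}

\begin{proof}
For $0\leq t\leq R$ put $V(R,t):=\int(Q_tP_Ru-u)$. This function is locally Lipschitz. It is non-increasing in $R$, because $P_{R+r}u=P_rP_Ru\leq P_Ru$.

\smallskip\noindent
\textsl{Step 1: $V$ is a cubic polynomial in $t$.}
Fix $R$, and let $k:=P_Ru$ and $w_t:=Q_tk$. The function $k(y)+|y|^2/(2R)$ is convex. For $0<t<R$, the minimum problem defining $w_t(z)$ is therefore strongly convex. It follows that $w_t\in C^{1,1}$, that $-(R-t)^{-1}I\leq D^2w_t\leq t^{-1}I$, and that
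\begin{equation}\label{f:sub}
Dw_t(z)=\xi\iff\xi\in\partial k(z-t\xi),
\end{equation}
where $\partial k$ is the subdifferential. Hence, for $t,t'\in(0,R)$, the map $\Phi(z):=z+(t'-t)Dw_t(z)$ is a bi-Lipschitz homeomorphism of the plane with positive Jacobian, and $Dw_{t'}\circ\Phi=Dw_t$. Changing variables,
\[
\int W(Dw_{t'})=\int W(Dw_t)\,\det\big(I+(t'-t)D^2w_t\big).
\]
The right-hand side is a quadratic polynomial in $t'$.

For large $|z|$, the vector $Dw_t(z)=Dg(z)$ has unit length, and $\pscal{Dg(z)}{z}<0$ by \eqref{f:g}. So $Dw_t$, which takes values in $\overline B_1(0)$, has degree one over every point of $B_1(0)$. The leading coefficient of the polynomial is then
\[
\int W(Dw_t)\det D^2w_t=\int_{B_1(0)}W=\frac\pi2 .
\]
By \eqref{f:HL} we have $\partial_tV=\frac12\int W(Dw_t)$. We conclude that
\begin{equation}\label{f:poly}
V(R,t)=a_0(R)+a_1(R)\,t+a_2(R)\,t^2+\frac\pi{12}\,t^3,\qquad0\leq t\leq R .
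\end{equation}
Interpolating at three fixed values of $t$ shows that the coefficients are locally Lipschitz on $(0,\infty)$.

\smallskip\noindent
\textsl{Step 2: monotonicity.}
By \eqref{f:sub}, $Dw_t\to Dk$ as $t\to0$ at every point where $k$ is differentiable. Hence $a_1(R)=\frac12\int W(DP_Ru)$. Since $a_0(R)=\int(P_Ru-u)$, formula \eqref{f:HL} gives $a_0'=-a_1$ a.e.

For a.e.\ $R$, we differentiate \eqref{f:poly} in $R$ at fixed $t<R$, and then let $t\to R$. We obtain
\[
-a_1+Ra_1'+R^2a_2'\leq0 .
\]
On the other hand, by \eqref{f:F} and \eqref{f:poly},
\[
F_u(R)=\frac3{R^2}\big[V(R,R)-V(R,0)\big]-\frac{\pi R}4=3\Big(\frac{a_1(R)}R+a_2(R)\Big).
\]
The previous inequality says precisely that $F_u'\leq0$ a.e.

\smallskip\noindent
\textsl{Step 3: the value at zero.}
Since $Q_RP_Ru\leq Q_Ru$, Proposition~\ref{p:small} gives $F_u(0+)\leq E_3(u)$. By Step 2, $F_u\leq E_3(u)$.

Now take $u=g$. By concavity, $Q_tP_Rg=P_{R-t}g$, that is $V(R,t)=a_0(R-t)$. By \eqref{f:poly}, $a_0$ is a cubic polynomial with leading coefficient $-\pi/12$, and $a_0(0)=0$. Hence
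\[
F_g(R)=-\frac{3a_0(R)}{R^2}-\frac{\pi R}4=\frac{b_1}R+b_2
\]
for some constants $b_1,b_2$. All jump points of $Dg$ are ridge points, so Proposition~\ref{p:small} gives $F_g(0+)=E_3(g)<\infty$. Thus $b_1=0$ and $b_2=E_3(g)$.
\end{proof}

\begin{Proposition}\label{p:cubic}
If $g\in\DD$, $u\in\Adm(g)$ and $u\neq g$, then $E_3(u)>E_3(g)$.
\end{Proposition}

\begin{proof}
We assume that $E_3(u)\leq E_3(g)$ and show that $u=g$. By Proposition~\ref{p:mono}, $F_u(R)\leq F_g(R)$ for all $R$. Since $Q_RP_Rg=g$, this reads
\begin{equation}\label{f:key}
\int(P_Rg-P_Ru)\leq\int(g-Q_RP_Ru).
\end{equation}
Both integrands are non-negative, because $u\leq g$. The one on the right is at most $g-u$, which is integrable.

We claim that the right-hand side tends to zero as $R\to\infty$. For $w=u$ or $w=g$, and $|\xi|\leq1$, put $w^*(\xi):=\sup_x[w(x)-\pscal{\xi}{x}]$. This function is finite and convex. We have
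\[
P_Rw(-R\xi)=\max_x\Big[w(x)-\pscal{\xi}{x}-\frac{|x|^2}{2R}\Big]-\frac R2(1+|\xi|^2),
\]
so that $(P_Rg-P_Ru)(-R\xi)\to g^*(\xi)-u^*(\xi)$. By Fatou's lemma and \eqref{f:key},
\[
\int_{B_1(0)}(g^*-u^*)\leq\liminf_{R\to\infty}\frac1{R^2}\int(P_Rg-P_Ru)=0 .
\]
By continuity, $u^*=g^*$ in $B_1(0)$. The same is true for $|\xi|=1$. Indeed, in that case $w(x)-\pscal{\xi}{x}$ is non-decreasing in the direction $-\xi$, so its supremum can be computed outside $Z$.

Fix $x$ and a sequence $R\to\infty$. Along a subsequence, the minimizers in \eqref{f:QP}, with $w=u$ and $t=R$, converge to some $\xi$. Along this subsequence
\[
\liminf Q_RP_Ru(x)\geq u^*(\xi)+\pscal{\xi}{x}=g^*(\xi)+\pscal{\xi}{x}\geq g(x).
\]
Thus $Q_RP_Ru\to g$ pointwise, and the claim follows by dominated convergence. By \eqref{f:key},
\begin{equation}\label{f:zero}
\lim_{R\to\infty}\int(P_Rg-P_Ru)=0 .
\end{equation}

Suppose now that $u(x_0)<g(x_0)$ at a point $x_0$ where $g$ is not differentiable. Choose $r,\eta>0$ with $u\leq g-\eta$ in $B_{2r}(x_0)$. The superdifferential of $g$ at $x_0$ contains a segment $\Gamma$ of length $\ell>0$.

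The function $x\mapsto g(x)-|x-y|^2/(2R)$ is $\frac1R$-strongly concave. Its maximum point $x(y)$ is a $1$-Lipschitz function of $y$, and $x(y)=x_0$ for $y\in x_0-R\Gamma$. If $\dist(y,x_0-R\Gamma)<r$, then $x(y)\in B_r(x_0)$. Treating separately the points $x$ inside and outside $B_{2r}(x_0)$, we find
\[
P_Ru(y)\leq P_Rg(y)-\min\Big\{\eta,\frac{r^2}{2R}\Big\}.
\]
These points $y$ fill a set of area at least $2rR\ell$. Hence $\int(P_Rg-P_Ru)\geq r^3\ell$ for large $R$, which contradicts \eqref{f:zero}.

So $u=g$ on the singular set of $g$, and Lemma~\ref{l:cone}(ii) gives $u=g$.
\end{proof}

We now exploit the classical Lorentz invariance of the eikonal equation. Let $v\in\R^2$ with $|v|<1$, and put $\gamma:=(1-|v|^2)^{-1/2}$. In coordinates in which $v=(|v|,0)$, let
\[
L_v(x_1,x_2,x_3):=\big(\gamma(x_1-|v|x_3),\ x_2,\ \gamma(x_3-|v|x_1)\big).
\]
This linear map preserves the form $x_1^2+x_2^2-x_3^2$ and the cone $\{x_3\leq-|(x_1,x_2)|\}$. If $w$ is $1$-Lipschitz, then
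\[
\Psi_w(x):=\big(\gamma(x_1-|v|w(x)),\,x_2\big)
\]
is a bi-Lipschitz homeomorphism of the plane. So $L_v$ maps the graph of $w$ onto the graph of a $1$-Lipschitz function $w^v$. It also maps subgraph onto subgraph, since the subgraph is the sum of the graph and the cone.

\begin{Lemma}\label{l:boost}
Let $g\in\DD$ and $u\in\Adm(g)$. Then $g^v\in\DD$ and $u^v\in\Adm(g^v)$. If $0\leq\rho<1$, $v=\rho(\cos\phi,\sin\phi)$ and $\lambda=\gamma^2-1$, then
\begin{equation}\label{f:avg}
\frac1{2\pi}\int_0^{2\pi}E_3(u^v)\,d\phi=\gamma\int_{J_u}\frac{s_u^3}{1+\lambda s_u^2}\,d\HH^1 .
\end{equation}
\end{Lemma}

\begin{proof}
The map $L_v$ sends a plane of slope $\xi$, $|\xi|\leq1$, to a plane of slope
\[
\Theta(\xi)=\frac{(\xi_1-|v|,\ \xi_2/\gamma)}{1-|v|\xi_1}.
\]
Here $\Theta$ is a diffeomorphism of the closed unit disc that preserves its boundary. Formula \eqref{f:g} describes the subgraph of $g$ as the intersection of a continuous family of half-spaces, one for each unit slope. So $g^v$ has the same form. Differentiability is preserved by $L_v$, hence $g^v\in\DD$. Moreover $u^v=g^v$ outside a compact set, and
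$Du^v=\Theta(Du)\circ\Psi_u^{-1}$ a.e. This field has unit length, and it is in $BV_{loc}$ by \cite[Thms.~3.16 and 3.96]{AFP}. Thus $u^v\in\Adm(g^v)$.

The map $\Psi_u$ sends Lebesgue points of $Du$ to Lebesgue points of $Du^v$. Let $x\in J_u$. By \eqref{f:blow}, the blow-up of $\Psi_u$ at $x$ is linear on each side of the tangent line, so $\Psi_u(x)\in J_{u^v}$. Hence $J_{u^v}=\Psi_u(J_u)$ up to an $\HH^1$-null set.

Write $s=s_u(x)$ and $a=c\tau$ in \eqref{f:blow}, where $\tau$ is a unit tangent to $J_u$, $c\geq0$ and $c^2+s^2=1$. The edge of the tangent wedge to the graph has direction $(\tau,c)$. Its image is
\[
L_v(\tau,c)=\ell\,(\tau',c'),\qquad|\tau'|=1,\qquad\ell c'=\gamma(c-\pscal{v}{\tau}),
\]
where $\ell>0$ is the tangential Jacobian of $\Psi_u$ along $J_u$. Put $s':=s_{u^v}(\Psi_u(x))$, so that $s'^2=1-c'^2$. Invariance of the quadratic form gives $\ell s'=s$, and therefore $\ell^2=s^2+\gamma^2(c-\pscal{v}{\tau})^2$. By the area formula,
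\begin{equation}\label{f:boosted}
E_3(u^v)=\int_{J_u}\frac{s^3}{s^2+\gamma^2(c-\pscal{v}{\tau})^2}\,d\HH^1 .
\end{equation}

To compute the average, let $\zeta:=\gamma c+is$. Since $\gamma^2\rho^2=\gamma^2-1$ and $c^2+s^2=1$, we have $\zeta^2-\gamma^2\rho^2=(c+i\gamma s)^2$. The residue theorem then gives
\[
\frac1{2\pi}\int_0^{2\pi}\frac{d\phi}{\zeta-\gamma\rho\cos\phi}=\frac1{c+i\gamma s},
\]
where the square root is fixed by the sign of the imaginary part. Taking imaginary parts,
\[
\frac1{2\pi}\int_0^{2\pi}\frac{d\phi}{s^2+\gamma^2(c-\rho\cos\phi)^2}=\frac\gamma{c^2+\gamma^2s^2}=\frac\gamma{1+\lambda s^2}.
\]
Together with \eqref{f:boosted}, this proves \eqref{f:avg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
Let $g$ be the signed distance, equal to $d$ in $\Omega$ and to $-\dist(\cdot,\Omega)$ outside. It has the form \eqref{f:g}, with $h$ the support function of $\Omega$, and it is differentiable outside $\overline\Omega$. So $g\in\DD$.

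Let $u\in\Sol_+(\Omega)$ with $u\neq d$, and extend it by $g$ outside $\Omega$. The extension belongs to $\Adm(g)$. Its gradient has the inward normal as trace on both sides of $\partial\Omega$, so the extension does not change the energy. The same applies to $d$.

For every $|v|<1$ we have $u^v\neq g^v$, and Proposition~\ref{p:cubic} gives $E_3(u^v)>E_3(g^v)$. By \eqref{f:avg},
\[
\int_{J_u}\frac{s_u^3}{1+\lambda s_u^2}\,d\HH^1>\int_{J_d}\frac{s_d^3}{1+\lambda s_d^2}\,d\HH^1\qquad\forall\lambda\geq0 .
\]
Both sides are integrable with respect to $m$, since $s^3/(1+\lambda s^2)\leq s/(1+\lambda)$ for $s\leq1$. Integrating, we obtain $E_f(u)>E_f(d)$.

Finally, $s^3$ has the form \eqref{f:cost} with $m=\delta_0$. For $1<p<3$ and $b:=(p-1)/2\in(0,1)$, we have
\[
s^p=\frac{\sin\pi b}\pi\int_0^\infty\frac{s^3}{1+\lambda s^2}\,\lambda^{-b}\,d\lambda .\qedhere
\]
\end{proof}

\begin{Remark}\label{r:sign}
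For $p=3$, uniqueness up to sign fails in the larger class $\Sol(\Omega)$. Take $\Omega=(0,4)\times(0,2)$, split into two squares. Let $u$ be the distance from the boundary of the first square on that square, and minus the analogous function on the second. Then $Du$ does not jump across the common side, and $E_3(u)=4=E_3(d)$. Our proof does not show whether $d$ is still a minimizer in $\Sol(\Omega)$ for $1<p\leq3$.
\end{Remark}

\section{Extensions and counterexamples}\label{s:ext}

\subsection{The total variation of the Hessian}
Fix a norm on symmetric matrices such that $\|\nu\otimes\nu\|=1$ for all unit vectors $\nu$, for instance the Euclidean one. Let $I(u):=\|D^2u\|(\Omega)$. For $n=2$ and $u\geq0$, the next statement is the main theorem of \cite{AG96}.

\begin{Theorem}\label{t:hess}
Let $\Omega\subset\R^n$ be a bounded convex open set. Then the minimizers of $I$ in $\Sol(\Omega)$ are exactly $d$ and $-d$.
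\end{Theorem}

\begin{proof}
Since $d$ is concave, $\|D^2d\|\leq\mu$, with equality for the jump parts. By Proposition~\ref{p:contact},
\[
\begin{split}
I(u)\geq\|D^2u\|(C)&\geq\|\widetilde D^2d\|(C)+\mu_j(C)+2\mu(\Omega\setminus C)\\
&=\|D^2d\|(C)+2\mu(\Omega\setminus C)\geq I(d)+\mu(\Omega\setminus C).
\end{split}
\]
If $I(u)=I(d)$, then $\mu(\Omega\setminus C)=0$, and we conclude as in Theorem~\ref{t:lin}.
\end{proof}

\subsection{Large exponents}
The following example confines to a convex domain two known ways of replacing a flat ridge. They are the cross-tie patterns in the plane (see \cite{ADM,ARS}) and the rotationally symmetric cells of \cite{DL}.

\begin{Proposition}\label{p:large}
Let $n=2$ and $p>3$, or $n\geq3$ and $p>1$. Then there are a bounded convex open set $\Omega\subset\R^n$ and a non-negative $u\in\Sol(\Omega)$ with $E_p(u)<E_p(d)$.
\end{Proposition}

\begin{proof}
Write $x=(x',x_n)$. Let $U:=\{|x'|\leq1,\ x_n=0\}$ and $S:=\{|x'|=1,\ x_n=0\}$. For $H>0$ take $\Omega:=\{\dist(\cdot,U)<H\}$. Then $d=H-\dist(\cdot,U)$ and $E_p(d)=\HH^{n-1}(U)$. Put
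\[
\varepsilon:=\sqrt{H^2+1}-H,\qquad w:=H+\varepsilon-\dist(\cdot,S),\qquad u:=\min\{d,w\}.
\]
We have $w\geq0$ in $\overline\Omega$. So $u$ is non-negative, vanishes on $\partial\Omega$, and satisfies $|Du|=1$ a.e. With $r:=1-|x'|$, the region where $w<d$ is
\[
r>\varepsilon,\qquad|x_n|<\frac{r^2-\varepsilon^2}{2\varepsilon}.
\]
It has finite perimeter, and $w$ is semiconvex near its closure. Hence $u\in\Sol(\Omega)$.

Up to a null set, $J_u$ has at most three parts. The first is $U\cap\{r<\varepsilon\}$, whose measure tends to zero as $H\to\infty$. The second consists of the two hypersurfaces $|x_n|=(r^2-\varepsilon^2)/(2\varepsilon)$, $r>\varepsilon$. On these, $s_u=\varepsilon/\sqrt{r^2+\varepsilon^2}$ and $s_u\,d\HH^{n-1}=dx'$. Their energy is at most
\[
2\int_{|x'|<1}\Big(\frac\varepsilon{\sqrt{r^2+\varepsilon^2}}\Big)^{p-1}dx',
\]
which also tends to zero, since $p>1$.

The third part lies on the axis $x'=0$. It is $\HH^{n-1}$-negligible if $n\geq3$. If $n=2$, then $s_u=(1+x_2^2)^{-1/2}$ there, and for $p>3$ its energy is at most
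\[
\int_\R(1+x_2^2)^{-p/2}\,dx_2<\int_\R(1+x_2^2)^{-3/2}\,dx_2=2=E_p(d).
\]
In both cases $E_p(u)<E_p(d)$ for large $H$.
\end{proof}

\subsection{Small exponents}
For $p<1$ we use the planar example of Bochard and Monteil \cite{BM}, with a non-negative competitor. Let $\Omega$ be the interior of the convex hull of $B:=B_1(0)$ and of the point $(1/\cos\theta,0)$, with $\theta>0$ small. The gradient of $d$ jumps along the segment from the origin to that point, and there $s_d=\sin\theta$. So $E_p(d)\geq\sin^p\theta$.

Let $u:=\dist(\cdot,\partial\Omega\cup\partial B)$, which belongs to $\Sol(\Omega)$. Its jump set consists of an arc of $\partial B$, two arcs of parabolas and a segment, of total length $O(\theta)$. Hence $E_p(u)=O(\theta)$, and $E_p(u)<E_p(d)$ for small $\theta$.

If $n\geq3$, take the domain $\Omega\times(-L,L)^{n-2}$ and the function
\[
\min\{u(x_1,x_2),\,L-|x_3|,\dots,L-|x_n|\}.
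\]
Its energy is $(2L)^{n-2}E_p(u)+O(L^{n-3})$. The distance function of the product is given by the same formula with $d$ in place of $u$, and its energy has the corresponding expansion. The strict inequality therefore persists for large $L$.

Combining this example with Theorems~\ref{t:lin} and~\ref{t:plane} and Proposition~\ref{p:large}, we obtain the complete list of exponents.

\begin{Corollary}\label{c:sharp}
Let $n\geq2$ and $p>0$. The distance function minimizes $E_p$ among the non-negative elements of $\Sol(\Omega)$, for every bounded convex open set $\Omega\subset\R^n$, if and only if
\[
n=2\ \text{ and }\ 1\leq p\leq3,\qquad\text{or}\qquad n\geq3\ \text{ and }\ p=1 .
\]
In these cases it is the only non-negative minimizer.
\end{Corollary}

\end{document}
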